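# Cocycle superrigidity for coinduced actions beyond property (T) and products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drimbe proved cocycle superrigidity for coinduced actions of property (T) groups and of product groups. For locally compact targets with a bi-invariant metric, we replace both hypotheses by a single weaker one: vanishing of first cohomology in the representations weakly contained in those induced from the subgroup. For countable targets we also treat hyperbolic groups whose boundary is connected without local cut points. In particular, Bernoulli shifts of lattices in all centre-free rank one simple Lie groups other than $PSL_2(\mathbb R)$ are W\*-superrigid. We also show that vanishing of the first $\ell^2$-Betti number does not imply $\mathcal U_{\rm fin}$-cocycle superrigidity.

## 1. Introduction

Let a countable group $\Gamma$ act on a countable set $I\neq\emptyset$. A *product action over $I$* is an action on $X=(X_0,\mu_0)^I$ of the form $(gx)_{gi}=\alpha(g,i)x_i$, where each $\alpha(g,i)$ is an automorphism of the standard probability space $(X_0,\mu_0)$. For $I=\Gamma/\Lambda$ these are the actions coinduced from $\Lambda$, and $\Lambda=\{e\}$ gives the Bernoulli shifts. The restriction of a product action to a subgroup is a product action.

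An action is *$G$-superrigid* if every measurable cocycle $c:\Gamma\times X\to G$ is cohomologous to a homomorphism. Popa's class $\mathcal U_{\rm fin}$ consists of the closed subgroups of unitary groups of separable II$_1$ factors.

### Previous results

Extending Popa's theorems on Bernoulli shifts [15, 16], Drimbe [6] proved the following. Let $H\le\Gamma$ have only infinite orbits on $\Gamma/\Lambda$. Suppose that $(\Gamma,H)$ has relative property (T), or that $\Lambda$ is amenable and $H$ commutes with a nonamenable subgroup $H'$. Then every $\mathcal U_{\rm fin}$-valued cocycle of a coinduced action untwists on $H$, and on $\Gamma$ if $H$ is w-normal. Novac and Vaes [12] recently gave a common framework for variants of Popa's argument.

Bernoulli shifts are also known to be $\mathcal U_{\rm fin}$-superrigid when $L\Gamma$ is $L^2$-rigid (Peterson–Sinclair [14]) and when $\Gamma$ is nonamenable and inner amenable (Tucker-Drob [20]). Bowen and Tucker-Drob [4] proved invariance under measure equivalence and treated lattices in products. To my knowledge, none of these criteria is known to apply to a lattice in $SO(n,1)$ or $SU(n,1)$.

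If $\beta_1^{(2)}(\Gamma)>0$, Bernoulli shifts are not $\mathbb T$-superrigid [14]. It has been an open problem, going back to Popa, whether Bernoulli shifts of nonamenable groups with $\beta_1^{(2)}=0$ are always $\mathcal U_{\rm fin}$-superrigid; see [4, Introduction] and [10, Problem IV].

### New results

Let $\lambda_I$ be the representation on $\ell^2(I)$. Call a unitary representation *$I$-tempered* if it is weakly contained in $\rho\otimes\lambda_I$ for some unitary representation $\rho$. For $I=\Gamma/\Lambda$ this means weak containment in a representation induced from $\Lambda$. If the stabilizers are amenable, it means weak containment in the regular representation.

**Theorem A.** *Let $\Gamma\curvearrowright X$ be a product action over $I$. Let $H\le\Gamma$ be finitely generated with only infinite orbits on $I$, and suppose that*
$$H^1(H,\pi)=0\quad\text{for every $I$-tempered representation $\pi$ of $H$.}\tag{$*$}$$
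*Let $G$ be a locally compact second countable group with a compatible bi-invariant metric, for example a countable or compact metrizable group. Then every cocycle $\Gamma\times X\to G$ is cohomologous to a cocycle $c$ that is a homomorphism on $H$.*

*Moreover, the subgroup $\{g: c(g,\cdot)\text{ is constant}\}$ contains the normalizer of each of its subgroups having only infinite orbits on $I$. In particular, it equals $\Gamma$ if $H$ is w-normal.*

Property (T) is the vanishing of $H^1(H,\pi)$ for *all* $\pi$, so it implies $(*)$. Condition $(*)$ also holds if $H=H_1\times H_2$ and neither factor preserves a mean on $I$. Indeed, both factors then have spectral gap in $\pi$, and the identity $(\pi(h_1)-1)b(h_2)=(\pi(h_2)-1)b(h_1)$ bounds every cocycle $b$. But $(*)$ also holds for many hyperbolic groups with the Haagerup property.

For countable targets we can go beyond $(*)$.

**Theorem B.** *The conclusions of Theorem A hold for every countable $G$ if $H$ acts on $I$ with amenable stabilizers and is either*

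*(a) an infinite hyperbolic group whose boundary is connected and has no local cut points, or*

*(b) a lattice in $\mathrm{Isom}(\mathbb H^n)$ with $n\ge3$.*

By [3], the groups in (a) are the one-ended hyperbolic groups that are not virtually surface groups and do not split over a two-ended subgroup.

**Corollary C.** *Let $\Gamma$ be as in Theorem B(a), or a lattice in a connected noncompact centre-free simple Lie group $L\not\cong PSL_2(\mathbb R)$. Let $\Gamma\curvearrowright X$ be coinduced from an amenable subgroup.*

1. *The action is $G$-superrigid for all countable $G$. For lattices with $L\not\cong PSL_2(\mathbb C)$, this holds for all $G$ in Theorem A.*
2. *If the action is free and $\Gamma$ has no nontrivial finite normal subgroup, the action is OE-superrigid. If in addition $\Gamma$ is hyperbolic or $L$ has rank one, it is W\*-superrigid.*

**Theorem D.** *There is a countable nonamenable group $\Gamma$ with $H^1(\Gamma,\ell^2\Gamma)=0$, hence $\beta_1^{(2)}(\Gamma)=0$, none of whose nontrivial Bernoulli shifts is $\mathbb T$-superrigid.*

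This answers the problem above negatively. The group is not finitely generated. In the other direction, Theorem B applies to the fundamental group of a compact hyperbolic 3-manifold with nonempty totally geodesic boundary. Its Gromov boundary is a Sierpiński carpet, and $\beta_1^{(2)}\ge-\chi>0$. Thus superrigidity for countable targets implies neither $\beta_1^{(2)}=0$ nor $\mathbb T$-superrigidity.

Theorem A covers all locally compact groups in $\mathcal U_{\rm fin}$. I do not know whether it holds for the remaining ones. For those we have the following complement.

**Proposition E.** *If all $\Gamma$-orbits on $I$ are infinite and the shift on $[0,1]^I$ is $\mathcal U_{\rm fin}$-superrigid, then so is every product action over $I$. In particular, Drimbe's product theorem holds for arbitrary $\Lambda$, provided $H'$ preserves no mean on $\Gamma/\Lambda$.*

### Method and credits

Following Popa, we compare $c(g,x)$ with $c(g,y)$, where $y$ is a small random perturbation of $x$. We rescale the discrepancy in an ultraproduct, as in the work of Mok, Korevaar–Schoen and Shalom on property (T). The main point is that the resulting Hilbert space cocycle is $I$-tempered. When it is bounded, the discrepancy can be halved, and we iterate.

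The idea of locating a rare event by the coordinates that carry its information is taken from Frączyk's work on sparse factors of iid [7]; see also [5]. Section 3 proves the version we need, using martingale estimates in the style of Kakutani and Liptser–Shiryaev. The use of an amalgam $A*_J(J\times\mathbb Z)$ in Theorem D was suggested by [13].

Identities between measurable functions hold almost everywhere. Terminology for unitary representations is applied to orthogonal ones by complexifying.

## 2. Product actions

**Lemma 1.** *Let $\rho$ be a representation on $\bigoplus_A\mathcal H_A$, where $A$ runs over the nonempty finite subsets of $I$ and $\rho(g)\mathcal H_A=\mathcal H_{gA}$. Then $\rho$ embeds in $\rho\otimes\lambda_I$.*

*Proof.* Use the isometry $\sum v_A\mapsto\sum v_A\otimes|A|^{-1/2}1_A$. ∎

This applies to the Koopman representation $\sigma$ on the mean zero functions of any product action $\Omega=\Omega_0^I$, with $\mathcal H_A=\bigotimes_{i\in A}L^2_0(\Omega_0)$. Taking norms coordinatewise maps the space of $\rho\otimes\lambda_I$ equivariantly to $\ell^2(I)$. This has two consequences.

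First, if all orbits on $I$ are infinite, every product action is ergodic.

Second, let $S\ni e$ be a finite symmetric generating set, with uniform measure $p_S$, and suppose $\lambda_I$ has no almost invariant vectors. Then $\|\sigma(p_S)|_{L^2_0}\|\le\varrho:=\|\lambda_I(p_S)\|<1$. With $C_0=(1-\varrho)^{-1}$, every product action therefore satisfies
$$\Big\|q-\int q\Big\|_2\le C_0\max_{s\in S}\|\sigma(s)q-q\|_2\qquad(q\in L^2(\Omega)).\tag{1}$$

The next lemma is the untwisting argument of Popa and Furman [15, 8].

**Lemma 2.** *Suppose all orbits on $I$ are infinite. Let $W,Y,X$ be product actions over $I$, and let $G$ be a Polish group with a bi-invariant metric $d$.*

*(a) If $a,a'$ are cocycles on $Y$ and $\Phi(gw,gy)=a(g,y)\Phi(w,y)a'(g,y)^{-1}$, then $\Phi:W\times Y\to G$ does not depend on $w$.*

*(b) Let $c$ be a cocycle on $X$. If some $F:X\times X\times[0,1]^I\to G$ satisfies $F(gx,gy,gr)=c(g,x)F(x,y,r)c(g,y)^{-1}$, then $c$ is cohomologous to a homomorphism.*

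*Proof.* (a) The function $d(\Phi(w,y),\Phi(w',y))$ is invariant, hence constant. By separability it takes arbitrarily small values with positive probability, so it is zero.

(b) Put $w=(x,r)$. By (a), $F(w,y)^{-1}F(w,y')$ does not depend on $w$. It thus equals $\varphi(y)^{-1}\varphi(y')$, where $\varphi=F(w_0,\cdot)$ for a typical $w_0$. Its equivariance says that $\varphi(gy)c(g,y)\varphi(y)^{-1}$ takes the same value at $y$ and at $y'$. ∎

Suppose $c$ is a homomorphism on a subgroup $H_0$ with infinite orbits, and $g$ normalizes $H_0$. Then $c(g,hx)=c(ghg^{-1})c(g,x)c(h)^{-1}$ for $h\in H_0$. By (a), with $Y$ a point, $c(g,\cdot)$ is constant. This and transfinite induction give the last part of Theorem A.

So in proving Theorems A and B we may assume $H=\Gamma$. Fix $S$ as above, with word length $|g|$. We may also assume that $\mu_0$ is not a point mass.

## 3. Locating sparse functions

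Let $(\Omega,\mu)=\Omega_0^I$ be a product action. Let $f$ be a probability density on $\Omega$ depending on finitely many coordinates, and write $P_f=f\mu$.

Order $I$ by independent uniform labels $r\in[0,1]^I$. Let $f_{<i}$ and $f_{\le i}$ be the conditional expectations of $f$ given the coordinates before $i$, respectively up to and including $i$. Set $p_i=f_{\le i}/f_{<i}$, with $p_i=1$ if the denominator vanishes. When the earlier coordinates are fixed, $p_i$ is a probability density in the $i$-th coordinate. Define
$$h_i=\|\sqrt{p_i}-1\|_{L^2(\Omega_0)},\qquad \zeta^f_i=h_i+\log^+p_i,\qquad \nu^f=\zeta^f/\|\zeta^f\|_{\ell^2(I)},$$
with $\nu^f=0$ if $\zeta^f=0$. The construction is equivariant: writing $gf=f\circ g^{-1}$,
$$\nu^{gf}(g\omega,gr)=\lambda_I(g)\nu^f(\omega,r).\tag{2}$$

**Lemma 3.** *There are $\varepsilon(\delta)>0$, tending to $0$ as $\delta\to0$, with the following property. If $f,f'$ are densities as above, each supported on a set of measure at most $\delta$, then*
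$$\iint\sqrt{ff'}\,\big(1-\langle\nu^f,\nu^{f'}\rangle\big)\,d\mu\,dr\le\varepsilon(\delta).$$

*Proof.* Fix $r$, and number the finitely many relevant coordinates in order. All estimates will be uniform in $r$.

*Step 1: $\zeta^f$ is large.* Fix $K\ge1$. Put $q_i=\min(p_i,e^K)$ and $\kappa=(1+e^{K/2})^2$. Then
$$q_i^2=1+2(q_i-1)+(q_i-1)^2\le1+2(p_i-1)+\kappa(\sqrt{p_i}-1)^2.$$
So the integral of $q_i^2$ in the $i$-th coordinate is at most $e^{\kappa h_i^2}$. As $h_i$ depends only on earlier coordinates, $\int\prod_i q_i^2e^{-\kappa h_i^2}\,d\mu\le1$.

On $E=\{\|\zeta^f\|\le K\}$ we have $\prod q_i=\prod p_i=f$ and $\sum h_i^2\le K^2$. Hence $\int_Ef^2\le e^{\kappa K^2}$, and Cauchy–Schwarz gives
$$P_f(\|\zeta^f\|\le K)\le(\delta e^{\kappa K^2})^{1/2}.\tag{3}$$

*Step 2: comparison with $\bar f=(f+f')/2$.* Bars denote the objects attached to $\bar f$. Fix $M\ge1$. We have
$$|h_i-\bar h_i|^2\le\|\sqrt{p_i}-\sqrt{\bar p_i}\|^2_{L^2(\Omega_0)}\le\int_{\Omega_0}p_i\log(p_i/\bar p_i).$$
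By the chain rule for relative entropy, $\mathbb E_f\|h-\bar h\|^2\le\int f\log(f/\bar f)\le\log2$.

Under $P_{\bar f}$, the ratios $Z_i=f_{\le i}/\bar f_{\le i}$ form a martingale in $[0,2]$ with $Z_0=1$. Since $P_f\le2P_{\bar f}$, we get $\mathbb E_f\sum(Z_i-Z_{i-1})^2\le2$. Stopping at the first $i$ with $Z_i<1/M$ gives $P_f(\min Z_i<1/M)\le1/M$. Outside this event,
$$|\log^+p_i-\log^+\bar p_i|\le|\log Z_i-\log Z_{i-1}|\le M|Z_i-Z_{i-1}|.$$
Markov's inequality now yields
$$P_f\big(\|\zeta^f-\zeta^{\bar f}\|>2M^2\big)\le4/M.\tag{4}$$

*Step 3.* Let $E_f$ be the union of the events in (3) and (4), with $K=M^3$. For $\delta$ small in terms of $M$, we have $P_f(E_f)\le5/M$, so $\int_{E_f}\sqrt{ff'}\le\sqrt{5/M}$. The same holds for $E_{f'}$. Outside $E_f\cup E_{f'}$ we have $\|\nu^f-\nu^{f'}\|\le 8/M$. Since $0\le\langle\nu^f,\nu^{f'}\rangle\le1$ everywhere, the integral is at most $2\sqrt{5/M}+32/M^2$. ∎

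Call a function on $\Gamma$ a *tempered coefficient* if it is a pointwise limit of functions $\langle(\rho\otimes\lambda_I)(g)v,v\rangle$, where $\rho$ and $v$ may vary.

**Lemma 4.** *Let $\pi$ act on $L^2(\Omega;\mathcal K)$ by $(\pi(g)v)(g\omega)=a(g,\omega)v(\omega)$, where $a$ is a cocycle into the orthogonal group of a separable real Hilbert space $\mathcal K$. If $v$ is supported on a set of measure less than $\delta$, then $\langle\pi(\cdot)v,v\rangle$ is uniformly within $2\varepsilon(\delta)\|v\|_2^2$ of a tempered coefficient.*

*Proof.* By approximation, it suffices to get the bound $\varepsilon(\delta)$ when $\|v\|_2=1$ and $v$ depends on finitely many coordinates. Let $f(\omega)=\|v(\omega)\|^2$, and let $\hat\pi$ be given by the same formula as $\pi$ on $L^2(\Omega\times[0,1]^I;\mathcal K)$. By (2),
$$(\hat\pi\otimes\lambda_I)(g)(v\otimes\nu^f)=\pi(g)v\otimes\nu^{gf}.$$
Apply Lemma 3 to $f$ and $gf$. ∎

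## 4. A criterion for superrigidity

In this section $G$ is a second countable Lie group with a bi-invariant metric. It may be disconnected or discrete.

**Lemma 5.** *There are a separable real Hilbert space $\mathcal K$, a continuous orthogonal representation $U$ of $G\times G$ on $\mathcal K$, an orthogonal involution $\iota$, and a homeomorphism $j$ of $G$ onto a closed subset of the unit sphere, such that:*

*(a) $U(a,a')j(k)=j(aka'^{-1})$ and $\iota j(k)=j(k^{-1})$.*

*(b) There is a finite-dimensional subspace $E$, invariant under all $U(a,a)$, on which $\iota=-1$, with $\operatorname{dist}(j(k)-j(k'),E)=o(\|j(k)-j(k')\|)$ as $k,k'\to e$.*

*(c) For some constant $C_1$, every $\xi$ in the convex hull of $j(G)$ satisfies $\operatorname{dist}(\xi,j(G))\le C_1(1-\|\xi\|^2)$.*

*Proof.* The group $G$ has arbitrarily small conjugation-invariant neighbourhoods of $e$. Hence it is unimodular and its Lie algebra $\mathfrak g$ has an Ad-invariant inner product. Take a smooth function $\phi\ge0$ of small support, radial in exponential coordinates, with a unique maximum at $e$ and $\|\phi\|_2=1$. It is invariant under conjugation and inversion. Put
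$$\mathcal K=L^2(G;\mathbb R),\quad j(k)=\phi(k^{-1}\,\cdot),\quad U(a,a')\xi(z)=\xi(a^{-1}za'),\quad\iota\xi(z)=\xi(z^{-1}).$$
For discrete $G$ we take $j(k)=\delta_k\in\ell^2G$.

Part (a) is immediate. The function $\langle j(k),j(e)\rangle$ is continuous, compactly supported, and equal to $1$ only at $e$. So $j$ is a homeomorphism onto a closed set. It is a smooth immersion, and (b) holds for $E=dj(\mathfrak g)$.

For (c), let $\xi=\sum p_lj(k_l)$ and $q=1-\|\xi\|^2$. Then $\sum p_lp_m\|j(k_l)-j(k_m)\|^2=2q$. After a translation we may thus assume $\sum p_ld_l^2\le2q$, where $d_l=\|j(k_l)-j(e)\|$. Let $Y_l=\log k_l$ if $k_l$ lies in a fixed small neighbourhood of $e$, and $Y_l=0$ otherwise. In both cases
$$|Y_l|=O(d_l),\qquad j(k_l)=j(e)+dj(Y_l)+O(d_l^2).$$
For $Y=\sum p_lY_l$ we get $|Y|^2=O(q)$ and $\xi=j(\exp Y)+O(q)$. ∎

Fix a cocycle $c:\Gamma\times X\to G$. For $0<t\le1$, let $\Omega_t$ be the space of pairs $(x,y)$ in which the $(x_i,y_i)$ are independent, each with law
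$$(1-t)\operatorname{diag}(\mu_0)+t\,\mu_0\otimes\mu_0.$$
This is a product action over $I$. Approximation by cylinder functions shows that
$$c(g,x)^{-1}c(g,y)\to e\quad\text{in measure on $\Omega_t$ as }t\to0.\tag{5}$$

The flip $\theta(x,y)=(y,x)$ preserves the measure and is essentially free when $I$ is infinite. Call $u:\Omega_t\to G$ *symmetric* if $u\circ\theta=u^{-1}$. The group $\Gamma$ acts on symmetric maps, and on $L^2(\Omega_t;\mathcal K)$, by
$$(g\cdot u)(gx,gy)=c(g,x)u(x,y)c(g,y)^{-1},$$
$$(\pi_t(g)\xi)(gx,gy)=U(c(g,x),c(g,y))\,\xi(x,y).$$
Thus $\pi_t(g)j(u)=j(g\cdot u)$. Put $D(u)=\max_{s\in S}\|j(s\cdot u)-j(u)\|_2$.

Suppose $t_n\to0$, and $u_n$ are symmetric maps on $\Omega_{t_n}$ with $u_n\to e$ in measure and $\delta_n:=D(u_n)>0$. By (5), $\delta_n\to0$. The cocycles
$$b_n(g)=\delta_n^{-1}\big(j(g\cdot u_n)-j(u_n)\big)$$
satisfy $\|b_n(g)\|_2\le|g|$. Along a fixed free ultrafilter, they define a cocycle $b$ for the ultraproduct $\pi$ of the $\pi_{t_n}$. We call $b$ a *blow-up* of $c$. Limits in $n$ are taken along this ultrafilter.

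**Proposition 6.** *If $\lambda_I$ has no almost invariant vectors and every blow-up of $c$ is bounded, then $c$ is cohomologous to a homomorphism.*

*Proof.* We claim that there is an integer $N$ with the following property. If $t\le1/N$ and $u$ is symmetric on $\Omega_t$ with $\|j(u)-j(e)\|_2\le1/N$, then some symmetric $u'$ satisfies
$$D(u')\le\tfrac12D(u),\qquad\|j(u')-j(u)\|_2\le N\,D(u).\tag{6}$$

Otherwise, take a counterexample $(t_n,u_n)$ for each $N=n$. Then $\delta_n>0$, and the resulting blow-up is bounded. So $b(g)=\pi(g)v-v$, with $v$ orthogonal to the invariant vectors.

Put $\eta=1/(4+16C_0C_1)$. As $0$ lies in the closed convex hull of $\pi(\Gamma)v$, there is a probability measure $p$, supported in a ball of some radius $\ell$, with $\|\pi(p)v\|<\eta/2$. Then $\|\sum_gp(g)(b(sg)-b(g))\|<\eta$ for $s\in S$. Hence, for ultrafilter-almost all $n$, the function $\xi_n=\sum_gp(g)j(g\cdot u_n)$ satisfies
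$$\max_{s\in S}\|\pi_{t_n}(s)\xi_n-\xi_n\|_2\le\eta\delta_n,\qquad\|\xi_n-j(u_n)\|_2\le\ell\delta_n.$$

Let $q_n(\omega)=1-\|\xi_n(\omega)\|^2$. Pointwise, $0\le q_n\le\sum_gp(g)\|j(g\cdot u_n)-j(u_n)\|^2$, so $\int q_n\le\ell^2\delta_n^2$. Also $\|\sigma(s)q_n-q_n\|_2\le2\eta\delta_n$. By (1),
$$\|q_n\|_2\le2C_0\eta\delta_n+\ell^2\delta_n^2.$$

By Lemma 5(c), there is a measurable $u_n'$ with $\|j(u_n')-\xi_n\|\le C_1q_n+\delta_n^2$ pointwise. Since $\xi_n\circ\theta=\iota\xi_n$, we can make $u'_n$ symmetric by choosing it first on a fundamental domain for $\theta$. Then
$$D(u_n')\le(1+4C_0C_1)\eta\delta_n+O(\delta_n^2)=\tfrac14\delta_n+O(\delta_n^2),$$
and $\|j(u_n')-j(u_n)\|_2=O(\delta_n)$. This contradicts the choice of $u_n$ and proves the claim.

By (5), choose $t=1/k\le1/N$ such that the constant map $e$ has $2N\,D(e)\le1/N$. Starting from $e$, we can apply (6) indefinitely, because the total displacement is at most $2N\,D(e)$. The iterates converge almost everywhere to a map $u:\Omega_t\to G$ with $D(u)=0$. So $g\cdot u=u$ for all $g$.

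For $(x,y,r)\in X\times X\times[0,1]^I$, let $z^m_i=y_i$ if $r_i\le m/k$, and $z_i^m=x_i$ otherwise. Each pair $(z^{m-1},z^m)$ is distributed as $\Omega_t$, and $z^0=x$, $z^k=y$. Lemma 2(b) applies to $F=u(z^0,z^1)\cdots u(z^{k-1},z^k)$. ∎

## 5. Proof of Theorem A

Call a vector *tempered* if the cyclic representation it generates is $I$-tempered. This holds if its diagonal coefficient is a tempered coefficient. The tempered vectors form a closed invariant subspace, on which the representation is $I$-tempered; see [1, Appendix F].

**Proposition 7.** *Every value of a blow-up is a tempered vector.*

*Proof.* Fix $h\in\Gamma$, and put $v_n=b_n(h)$ and $v=b(h)$. Let $v^M$ be the vector represented by $v_n^M=v_n1_{\{\|v_n(\omega)\|\le M\}}$. These vectors are bounded and have orthogonal increments in $M$. So they converge to a vector $v^\infty$ as $M\to\infty$.

The function $v_n-v_n^M$ is supported on a set of measure at most $|h|^2/M^2$. By Lemma 4, letting $M\to\infty$, the vector $v-v^\infty$ is tempered. It remains to show that each $v^M$ is tempered.

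Let $\beta_n$ be the pointwise orthogonal projection of $v_n^M$ to $E$. Both $u_n$ and $h\cdot u_n$ tend to $e$ in measure. Lemma 5(b) and the bound $\|v_n^M\|_\infty\le M$ therefore give $\|v_n^M-\beta_n\|_2\to0$. Symmetry gives $v_n\circ\theta=\iota v_n$, so
$$\beta_n\circ\theta=-\beta_n.$$

Extend $\Omega_{t_n}$ to the product action $\Omega_n'$ on triples $(x,y,z)$, where $x_i,y_i,z_i$ are one common sample with probability $1-t_n$ and three independent samples with probability $t_n$. Define a representation on $L^2(\Omega_n';E)$ by
$$(\rho_n(g)\beta)(g\omega)=U(c(g,z),c(g,z))\,\beta(\omega).$$
The $\beta_n$ are uniformly bounded and $E$ is finite-dimensional. So (5), applied to $(z,x)$ and $(z,y)$, gives
$$\|\pi_{t_n}(g)\beta_n-\rho_n(g)\beta_n\|_2\to0.\tag{7}$$

Let $\theta_i$ exchange $x_i$ and $y_i$ and fix everything else. For finite $A\subset I$, let $\mathcal H_A\subset L^2(\Omega_n';E)$ be the subspace where $\theta_i=-1$ for $i\in A$ and $\theta_i=1$ for $i\notin A$. By density of cylinder functions, $L^2(\Omega_n';E)=\bigoplus_A\mathcal H_A$, and $\theta$ acts on $\mathcal H_A$ as $(-1)^{|A|}$. Hence $\beta_n\perp\mathcal H_\emptyset$.

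Each $\theta_i$ fixes $z$, so $\rho_n(g)\mathcal H_A=\mathcal H_{gA}$. By Lemma 1, $\langle\rho_n(\cdot)\beta_n,\beta_n\rangle$ is a tempered coefficient. By (7), $v^M$ is tempered. ∎

*Proof of Theorem A.* The representation $\lambda_I$ has no nonzero invariant vectors, and $H^1(\Gamma,\lambda_I)=0$ by $(*)$. By Guichardet's lemma [1, §2.12], it has no almost invariant vectors. If $G$ is a Lie group, Proposition 7 and $(*)$ show that all blow-ups are bounded, and Proposition 6 applies.

In general, $G=\varprojlim G/K_m$ for a decreasing sequence of compact normal subgroups with Lie quotients [9]. These quotients have bi-invariant metrics. Choose $\varphi_m:X\to G/K_m$ such that $\varphi_m(gx)c(g,x)\varphi_m(x)^{-1}$ is independent of $x$. By Lemma 2(a), $\varphi_m$ is unique up to left multiplication by a constant. We can therefore arrange inductively that $\varphi_{m+1}$ lifts $\varphi_m$. The inverse limit of the $\varphi_m$ untwists $c$. ∎

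## 6. Proof of Theorem B and Corollary C

Now $\Gamma$ is as in Theorem B and $G$ is countable. Since $\Gamma$ is nonamenable and its stabilizers on $I$ are amenable, $\lambda_I$ has no almost invariant vectors. By Proposition 6, it suffices to show that every blow-up $b$ is bounded.

### Geometry

Let $\mathbb X$ be the Cayley graph in case (a) and $\mathbb H^n$ in case (b). Fix a base point $o$, put $\overline{\mathbb X}=\mathbb X\cup\partial\mathbb X$, and write $(\cdot|\cdot)$ for Gromov products. Let $\Delta_0=\max_{s\in S}d(o,so)$ and
$$\mathrm{Sh}(R,\Delta)=\{g\in\Gamma:|d(o,go)-R|\le\Delta\}.$$
We use three facts.

**(G1)** The boundary is connected and locally connected [2, 19]. As it has no local cut points, a connected open subset stays connected when finitely many points are removed.

**(G2)** The random walk on $\Gamma$ with step law $p_S$ converges almost surely to a point of $\partial\mathbb X$, whose law has no atoms [11].

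**(G3)** There is a constant $\Delta$ with the following property. Let $V\subset\partial\mathbb X$ be connected and open, let $R_k\to\infty$ be integers, and let $g_k,g_k'\in\mathrm{Sh}(R_k,\Delta_0)$ converge to points of $V$. Then, for large $k$, there are Cayley graph paths from $g_k$ to $g_k'$ inside $\mathrm{Sh}(R_k,\Delta)$ which accumulate only in $\overline V$ as $k\to\infty$.

To prove (G3) in case (a), recall that every vertex is within bounded distance of a geodesic ray from $o$. For large $k$, the rays passing near $g_k$ and $g_k'$ end in $V$. As $V$ is connected, their endpoints are joined by a finite chain in $V$ whose consecutive Gromov products are at least $R_k$. On the corresponding rays, consecutive points at distance $R_k$ from $o$ are a bounded distance apart. Join them by geodesics.

In case (b), fix an invariant family of open horoballs with disjoint closures, at distance more than $\Delta_0$ from $\Gamma o$, whose complement is cocompact. The family is empty for a uniform lattice. Project $g_ko$ and $g_k'o$ radially to the sphere of radius $R_k$, and join them by the radial image of a path in $V$. The horoballs meet this sphere in finitely many disjoint round caps, whose visual diameters tend to $0$ uniformly as $k\to\infty$. Since $n\ge3$, the boundaries of the caps are connected, so we can reroute the path along them. By cocompactness, a Cayley graph path follows the new path at bounded distance.

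### An invariant measure on marked partitions

Let $\mathcal P$ be the compact space of partitions of $\Gamma$. For $P\in\mathcal P$, put
$$\partial P=\{g:g\not\sim gs\text{ for some }s\in S\}.$$
The sets $O_g=\{P:g\in\partial P\}$ are clopen.

For $\omega\in\Omega_{t_n}$, define $P_\omega$ by declaring $g\sim h$ if $(g\cdot u_n)(\omega)=(h\cdot u_n)(\omega)$. Then $P_{g\omega}=gP_\omega$. Write $\mu_n$ for the measure on $\Omega_{t_n}$, and let $B_n=\{\omega:P_\omega\in O_e\}$. Since $j(k)=\delta_k$,
$$0<\mu_n(B_n)\le|S|\delta_n^2/2\to0.\tag{8}$$

Choose cylinder sets $B_n'$ with $\mu_n(B_n\triangle B_n')=o(\mu_n(B_n))$, and put $f_n=1_{B_n'}/\mu_n(B_n')$. Lemma 3 gives, for all $g,h\in\Gamma$,
$$\int_{gB_n\cap hB_n}\int\big(1-\langle\nu^{gf_n},\nu^{hf_n}\rangle\big)\,dr\,d\mu_n=o(\mu_n(B_n)).\tag{9}$$

As the stabilizers are amenable, there is an equivariant map $i\mapsto\kappa_i$ from $I$ to the probability measures on $\overline{\mathbb X}$. Put $\kappa(\nu)=\sum_i\nu_i^2\kappa_i$. On the unit ball of $\ell^2(I)$ we have $\|\kappa(\nu)-\kappa(\nu')\|\le2\|\nu-\nu'\|$. Define measures on $\mathcal P\times\overline{\mathbb X}$ by the weak\* limits
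$$m^g=\lim_n\frac1{\mu_n(B_n)}\int_{gB_n}\int\delta_{P_\omega}\otimes\kappa\big(\nu^{gf_n}(\omega,r)\big)\,dr\,d\mu_n(\omega).$$

By (9) with $g=h$, each $m^g$ is a probability measure on $O_g\times\overline{\mathbb X}$. By (9) in general, $m^g$ and $m^h$ agree over $O_g\cap O_h$. By (2), $hm^g=m^{hg}$. So the $m^g$ glue to a $\sigma$-finite invariant measure $m$ on $(\bigcup_gO_g)\times\overline{\mathbb X}$.

For a clopen set $C\subset\mathcal P$ covered by finitely many $O_g$,
$$m(C\times\overline{\mathbb X})=\lim_n\mu_n(P_\omega\in C)/\mu_n(B_n).\tag{10}$$
Together with (8), this gives
$$\|b(g)\|^2\le|S|\;m(e\not\sim g).\tag{11}$$

### The random walk settles in one class

Let $\mathcal G_k(P)$ be the probability that the walk started at $e$ is in $\partial P$ at time $k$. By (10) and the spectral gap from Section 2,
$$\|\mathcal G_k\|_{L^2(m)}^2=\lim_n\frac{\|\sigma(p_S)^k1_{B_n}\|_2^2}{\mu_n(B_n)}\le\lim_n\big(\mu_n(B_n)+\varrho^{2k}\big)=\varrho^{2k}.$$
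So $\mathcal G=\sum_{k\ge0}\mathcal G_k$ lies in $L^2(m)$. For almost every $P$, the walk thus visits $\partial P$ only finitely often, and eventually stays in one class of $P$. We show that this class is deterministic.

For integers $R,M\ge1$, let
$$N_{R,M}(P,\xi)=\{g\in\partial P\cap\mathrm{Sh}(R,\Delta):(go|\xi)_o\le M\}.$$
By invariance of $m$,
$$\int|N_{R,M}|\,dm=\int\#\{g\in\mathrm{Sh}(R,\Delta):(o|\xi)_{g^{-1}o}\le M\}\,dm^e.$$
A point $g^{-1}o$ counted on the right is within $M+O(1)$ of a fixed geodesic from $o$ to $\xi$, and at distance $R+O(1)$ from $o$. The integrand is therefore bounded independently of $R$ and $\xi$. By Fatou's lemma, almost every $(P,\xi)$ satisfies $\liminf_R|N_{R,M}|<\infty$ for all $M$.

Fix such a pair, with $\mathcal G(P)<\infty$. For each $M$, choose a sequence $R_k^M\to\infty$ along which the sets $N_{R_k^M,M}$ accumulate only in a finite set $F_M\subset\partial\mathbb X$.

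Run two independent walks from $e$. By (G2), their limits $\eta,\eta'$ almost surely avoid the countable set $\{\xi\}\cup\bigcup_MF_M$. By (G1), there is a connected open set $V_0\ni\eta,\eta'$ with $\xi\notin\overline{V_0}$. Choose $M$ such that $(\cdot|\xi)_o\le M$ on a neighbourhood of $\overline{V_0}$ in $\overline{\mathbb X}$. By (G1) again, there is a connected open set $V\ni\eta,\eta'$ with $\overline V\subset V_0\setminus F_M$.

Let $g_k,g_k'$ be the first points of the two walks in $\mathrm{Sh}(R_k^M,\Delta_0)$, and join them as in (G3). For large $k$, any vertex of this path lying in $\partial P$ would belong to $N_{R_k^M,M}$. Since $\overline V\cap F_M=\emptyset$, there is no such vertex for large $k$. Hence $g_k\sim g_k'$, and the two walks settle in the same class.

It follows that there is a class $C(P)$ in which the walk settles almost surely. By irreducibility, the same is true from every starting point, so $C(gP)=gC(P)$. If $e\notin C(P)$, the walk must visit $\partial P$, so $\mathcal G(P)\ge1$. Therefore
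$$m(e\not\sim g)\le2\,m(e\notin C(P))\le2\|\mathcal G\|^2_{L^2(m)}.$$
By (11), $b$ is bounded. This proves Theorem B. ∎

### Proof of Corollary C

If $L$ is not locally isomorphic to $SO(n,1)$ or $SU(n,1)$, then $\Gamma$ has property (T), and Theorem A applies.

Consider $SO(n,1)$ with $n\ge4$ and $SU(n,1)$ with $n\ge2$. Passing to a finite central extension does not affect $(*)$, so take $L$ to be one of these groups. We use three results of Shalom [18, Theorems 1.9, 1.10 and 2.1]:

- $H^1(\Gamma,\pi)\cong H^1(L,\mathrm{Ind}_\Gamma^L\pi)$ for every unitary representation $\pi$ of a lattice $\Gamma$.
- Representations of $L$ weakly contained in the regular representation are strongly $L^2$.
- Strongly $L^p$ representations of $L$ have vanishing $H^1$ if $p<n-1$, respectively $p<2n$.

Induction preserves weak containment, so $(*)$ holds and Theorem A applies. Lattices in $PSL_2(\mathbb C)$ and the hyperbolic groups are covered by Theorem B. This proves (1).

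Suppose $\Gamma$ has no nontrivial finite normal subgroup. A free weakly mixing action of $\Gamma$ that is superrigid for countable targets is then OE-superrigid [15, Theorem 5.6], [8, Theorem 1.8]. For nonelementary hyperbolic groups and rank one lattices, $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy, for every free ergodic measure preserving action [17]. This gives (2). ∎

## 7. Proof of Theorem D

We impose more and more linear conditions on cocycles until no $\ell^2$-cocycle survives. Each condition can be met modulo $\mathbb Z$, up to a constant, by a very small correction. A circle-valued cocycle therefore does survive.

Let $A$ be a group with a finite generating set $S$, and let $J\le A$. Write $\mathcal Z(A,J)\subset(\ell^2A)^S$ for the space of cocycles into the left regular representation that vanish on $J$. It is a Hilbert module under right translation; let $d(A,J)$ be its von Neumann dimension. For $a\in A$, let $q(a)\in LA$ be the projection onto the closure of $\{b(a):b\in\mathcal Z(A,J)\}$. The trace is denoted $\tau$.

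We use two standard facts from free probability [21].

**(F1)** If $Y$ is a sum of $N$ free Haar unitaries, the law of $Y^*Y/N$ converges as $N\to\infty$ to the free Poisson law of rate one, which has no atoms.

**(F2)** Free projections $P_1,P_2$ with traces $\alpha_1+\alpha_2>1$ satisfy
$$P_1+P_2\ge1-\sqrt{\alpha_1(1-\alpha_2)}-\sqrt{\alpha_2(1-\alpha_1)}>0.$$
In particular, $P_1+P_2\ge c_\gamma>0$ whenever $\alpha_1+\alpha_2\ge1+\gamma$, with $c_\gamma$ depending only on $\gamma>0$.

**Lemma 8.** *Suppose $\alpha=\tau(q(a))>0$, and let $\epsilon>0$. There are a group $A'=A*\langle s\mid s^m\rangle*F(z_1,\dots,z_{2N})$ and an element $w\in A'$ such that, with $J'=\langle J,z_1,\dots,z_{2N},w\rangle$:*

*(i) $d(A',J')\le d(A,J)-\alpha/2$.*

*(ii) For every $v\in\ell^2A'$, there is a cocycle $\beta:A'\to\ell^2A'$ vanishing on $J$ and on all $z_i$, with $\beta(w)=v$ and $\|\beta(g)\|\le\epsilon\|v\|$ for $g\in S\cup\{s\}$.*

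*Proof.* Let $m=\lfloor1/\alpha\rfloor+1$, so that $\alpha/2\le1/m<\alpha$. Put
$$w=z_1a\,z_2s\,z_3a\,z_4s\cdots z_{2N-1}a\,z_{2N}s.$$
Let $y_i$ be the prefix of $w$ ending with $z_i$. Then $A'=A*\langle s\rangle*F(y_1,\dots,y_{2N})$. In $LA'$, set
$$Y_1=\sum_{i\text{ odd}}y_i,\qquad Y_2=\sum_{i\text{ even}}y_i,\qquad p=1-\frac1m\sum_{k=0}^{m-1}s^k.$$

Let $\mathcal Z'$ be the module of cocycles $A'\to\ell^2A'$ vanishing on $J$ and on the $z_i$. Such a cocycle is specified freely by its restriction to $A$ and by its value at $s$, which lies in $p\,\ell^2A'$. The restrictions form the module induced from $\mathcal Z(A,J)$. Hence $\dim\mathcal Z'=d(A,J)+1-1/m$.

Evaluation at $w$ is the operator $T\beta=Y_1\beta(a)+Y_2\beta(s)$ on $\mathcal Z'$. Thus
$$TT^*=Y_1hY_1^*+Y_2pY_2^*,$$
where $h=\mathrm{ev}_a\mathrm{ev}_a^*\in LA$ is computed on $\mathcal Z(A,J)$. It has support $q(a)$ and does not depend on $N$.

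Let $\gamma=(\alpha-1/m)/4$. Choose $0<\kappa\le1$ and a projection $q\in LA$ with $h\ge\kappa q$ and $\tau(q)\ge\alpha-\gamma$. Choose $M$ with $\kappa Mc_\gamma\ge\epsilon^{-2}$. By (F1), for large $N$ the spectral projections of $Y_1^*Y_1$ and $Y_2^*Y_2$ for $[0,M]$ have trace at most $\gamma$.

Let $P_1,P_2$ be the spectral projections of $Y_1qY_1^*$ and $Y_2pY_2^*$ for $[M,\infty)$. The operator $Y_1qY_1^*$ has the same law as $qY_1^*Y_1q$, so the min-max principle gives $\tau(P_1)\ge\tau(q)-\gamma$. Likewise $\tau(P_2)\ge\tau(p)-\gamma$. Hence $\tau(P_1)+\tau(P_2)\ge1+\gamma$.

The projections $P_1,P_2$ are free. Indeed, $A'=\langle y_1\rangle*A''$, where $A''$ is generated by $A$, $s$, the $y_i$ with $i$ even, and the $y_1^{-1}y_i$ with $i$ odd. We have $P_1\in y_1L(A'')y_1^{-1}$ and $P_2\in L(A'')$.

By (F2), $TT^*\ge\kappa M(P_1+P_2)\ge\epsilon^{-2}$. So $T$ has a right inverse of norm at most $\epsilon$, which is (ii). Its kernel $\mathcal Z(A',J')$ has dimension $d(A,J)-1/m$, which gives (i). ∎

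**The group.** Start with the free group $A_0=F(a_0,z,z')$ and $J_0=\langle z,z'\rangle$. At stage $n\ge1$, pick $a_n\in A_{n-1}$, arranging by diagonal enumeration that every element of $A=\bigcup A_n$ is picked infinitely often. Let $q_n$ be the projection $q(a_n)$ for the pair $(A_{n-1},J_{n-1})$.

If $q_n=0$, keep the pair unchanged. Otherwise, apply Lemma 8 with $\epsilon=2^{-n}/10$ to obtain $(A_n,J_n)$ and $w_n$, and add the new letters to the generating set. By (i), $\sum_n\tau(q_n)<\infty$. Put $J=\bigcup J_n$ and
$$\Gamma=A*_J(J\times\langle t\rangle),\qquad\langle t\rangle\cong\mathbb Z.$$

**Vanishing of $H^1(\Gamma,\ell^2\Gamma)$.** Let $b:\Gamma\to\ell^2\Gamma$ be a cocycle. For $g\in J$,
$$(g-1)b(t^k)=(t^k-1)b(g).$$
Since $J_0$ is nonamenable, $b$ is bounded on $\langle t\rangle$. After subtracting a coboundary, $b(t)=0$. Then $b(g)$ is $t$-invariant for $g\in J$, so $b|_J=0$.

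Decomposing $\ell^2\Gamma$ along the right cosets of $A_{n-1}$ gives $b(a_n)=q_nb(a_n)$. As $\tau(q_n)\to0$, we have $q_n\to0$ strongly. Each $a\in A$ equals $a_n$ infinitely often, so $b(a)=0$. Hence $b=0$.

**A nontrivial cocycle.** Let $X$ be a nontrivial Bernoulli shift of $\Gamma$, and let $\mathcal H=L_0^2(X;\mathbb R)$. By Lemma 1 and Fell absorption, its complexification embeds in a multiple of the regular representation. So Lemma 8(ii) also holds with values in $\mathcal H$: solve in each copy, project, and take real parts.

We construct cocycles $b_n:A_n\to\mathcal H$ such that $e^{2\pi ib_n(g)}$ is a constant function for every $g\in J_n$. Let $b_0$ vanish on $J_0$, and let $b_0(a_0)$ take the values $\pm1/4$ with equal probability.

At a stage where the pair changes, extend $b_{n-1}$ to a cocycle $\tilde b$ on $A_n$ vanishing on the new letters. Let $F$ be the fractional part of the function $\tilde b(w_n)$. Apply (ii) to $v=\int F-F$, which has norm at most $1$, and put $b_n=\tilde b+\beta$. Then $b_n(w_n)$ is constant modulo $\mathbb Z$. Also $b_n=b_{n-1}$ on $J_{n-1}$, and $b_n$ vanishes on the new $z_i$. So $b_n$ has the required property.

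The corrections are summable on each generator. Thus $b_n$ converges to a cocycle $b:A\to\mathcal H$, with $b=b_n$ on $J_n$ and $\|b(a_0)-b_0(a_0)\|_2\le1/10$.

Put $c(g,x)=\exp(2\pi i\,b(g)(gx))$. This is a $\mathbb T$-valued cocycle for $A$ which is independent of $x$ on $J$. It therefore extends to $\Gamma$ by $c(t,x)=1$.

The function $e^{2\pi ib_0(a_0)}$ has $L^2$-distance $1$ from the constants, and $2\pi/10<1$. So $c(a_0,\cdot)$ is not constant. Suppose $c(g,x)=\chi(g)\varphi(gx)\varphi(x)^{-1}$ for a character $\chi$. Then $\varphi$ is an eigenfunction of the mixing transformation $t$, hence constant. This makes $c(a_0,\cdot)$ constant, a contradiction. ∎

By [14], $L\Gamma$ is also not $L^2$-rigid, although $\beta_1^{(2)}(\Gamma)=0$.

## 8. Proof of Proposition E

Let $c:\Gamma\times X\to G$ be a cocycle, with $G$ closed in the unitary group of a II$_1$ factor $\mathcal N$. Put $Y=X\times X$. For $(x,y,r)\in Y\times[0,1]^I$, let $(z_i,z_i')=(x_i,y_i)$ if $r_i<1/2$, and $(z_i,z_i')=(y_i,x_i)$ otherwise.

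The cocycle $c(g,z)$ on $Y\times[0,1]^I$ can be viewed as a cocycle on $[0,1]^I$ with values in $L^0(Y,G)\rtimes\Gamma$, whose $\Gamma$-component is $g$. This group is closed in the unitary group of the tracial algebra $(L^\infty(Y)\bar\otimes\mathcal N)\rtimes\Gamma$, so it belongs to $\mathcal U_{\rm fin}$. By hypothesis, the cocycle untwists. By Lemma 2(a), the $\Gamma$-component of the untwisting map is constant, and we may take it to be $e$.

This says that $c(g,z)$ is cohomologous to a cocycle depending only on $(x,y)$. Replacing $r$ by $1-r$ shows that $c(g,z')$ is cohomologous to the same cocycle. The map $(x,y,r)\mapsto(z,z',r)$ is an equivariant measure preserving automorphism of $X\times X\times[0,1]^I$. So Lemma 2(b) shows that $c$ is cohomologous to a homomorphism.

For the last assertion, recall Popa's theorem [16, Theorem 1.1]. If $H,H'$ are commuting infinite subgroups, then an s-malleable action of $HH'$ which is weakly mixing on $H$ and has stable spectral gap on $H'$ is $\mathcal U_{\rm fin}$-superrigid. The shift on $[0,1]^I$ is s-malleable. By Section 2, it has the other two properties when $H$ has only infinite orbits and $H'$ preserves no mean on $I$. Hence every $\mathcal U_{\rm fin}$-valued cocycle of a product action untwists on $HH'$. The argument following Lemma 2 extends this to $\Gamma$ when $H$ is w-normal. ∎
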